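\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{ytableau}
\usepackage{hyperref}

\newcommand{\defi}[1]{{\upshape\sffamily #1}}
\newcommand{\bw}{\bigwedge\nolimits}
\newcommand{\oo}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\lra}{\longrightarrow}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sc}{\mathbb{S}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
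\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Invariants of $N$ points]{Generators and relations for the invariants of $N$ points on a projective variety}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let a complex reductive group $G$ act linearly on a projective variety $X$. We show that the coordinate rings of the quotients $X^N/\!\!/G$ have generators and relations in degrees bounded independently of $N$ and of the weights on the factors, which answers a question of Howard--Millson--Snowden--Vakil. For points in $\PP^{r-1}$ the invariants of degree at most $r^2/4$ generate; for $r=2$ this is Kempe's theorem of 1894. The proof uses transpose duality to turn multiplication of invariants into a restriction map, whose kernel is controlled by Bott's theorem.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

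Fix $r\geq 2$ and non-negative integers $w=(w_1,\dots,w_N)$ whose sum is divisible by $r$. The moduli space of $N$ points in $\PP^{r-1}$ with weights $w$ has homogeneous coordinate ring
\begin{equation}\label{eq:points}
 R(w)=\bigoplus_{k\geq 0}\left(\Sym^{kw_1}\CC^r\oo\cdots\oo\Sym^{kw_N}\CC^r\right)^{\SL_r},
\end{equation}
graded by $k$. We are interested in the degrees of its generators and relations. For $r=2$ the answer does not depend on $N$. Kempe \cite{Kempe} showed that $R(w)$ is generated in degree one, and Howard, Millson, Snowden and Vakil \cite{HMSV} showed that the relations are generated by quadrics, apart from the Segre cubic for six points. For $r\geq 3$ degree one no longer suffices, already for six points in the plane \cite{DO}. Howard \cite{Howard} proved that $R(w)$ is finite over the subring generated in degree one. The best general degree bound known to us is due to Howard and McAllister \cite{HM}: the generators have degree less than the Krull dimension. For most weights this reads $(r-1)(N-r-1)$, which grows with $N$. In the introduction to \cite{HMSV} it is asked whether the behavior seen on the line is general, that is, whether for any $X$ and $G$ the generators and relations for $X^N/\!\!/G$ are inherited from a bounded number of points. We prove that they are, for every reductive group over $\CC$.

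The general setting is as follows. Let $G$ be a complex reductive group, not necessarily connected. Let $E$ be a representation of dimension $r$, and let $A$ be the quotient of $\Sym(E)$ by a proper homogeneous $G$-stable ideal, so that $G$ acts on $X=\Proj(A)$. For $w\in\ZZ_{\geq0}^N$ the quotient $X^N/\!\!/G$ with weights $w$ is the projective spectrum of
\[
 R(w)=\bigoplus_{k\geq 0}R(w)_k,\qquad R(w)_k=\left(A_{kw_1}\oo\cdots\oo A_{kw_N}\right)^G.
\]

\begin{theorem}\label{thm:main}
There are integers $K\geq 1$ and $\beta_0,\beta_1,\beta_2,\dots$, depending only on $G$ and $A$, with the following property. For every $N$ and every $w\in\ZZ_{\geq0}^N$, the ring $R=R(w)$ satisfies
\[
 \Tor_p^{\Sym(R_K)}(R,\CC)_j=0\quad\mbox{ for all }p\geq 0\mbox{ and }j>\beta_p,
\]
where $R_K$ is placed in degree $K$. In particular, every $R(w)$ has a presentation as a $\CC$-algebra with generators and relations of degree at most $\beta=\max(K,2\beta_0,\beta_1)$.
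\end{theorem}

When all the weights equal $1$, there are three ways to make new invariants from old ones. One can permute the points, multiply two invariants of the same set of points, or multiply two invariants of the same degree in disjoint sets of points. The following is a precise form of inheritance (see Section~\ref{subsec:presentation} for the definitions).

\begin{corollary}\label{cor:presentation}
The collection of rings $R(1^N)$, $N\geq 1$, is finitely presented with respect to these three operations.
\end{corollary}

For the rings \eqref{eq:points} we obtain a small explicit bound on the generators.

\begin{theorem}\label{thm:points}
Let $R=R(w)$ be the ring \eqref{eq:points}. Then
\[
 R_1\cdot R_k=R_{k+1}\quad\mbox{ for all }k\geq\lfloor r^2/4\rfloor.
\]
Hence $R$ is generated in degrees at most $\lfloor r^2/4\rfloor$, and for $k\geq\lfloor r^2/4\rfloor$ its $k$-th Veronese subring is generated by $R_k$.
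\end{theorem}

For $r=2$ this is Kempe's theorem. For $r=3$ it says that the invariants of any number of points in the plane are generated in degrees $1$ and $2$, which is optimal. Polynomial growth in $r$ cannot be avoided: we show that $2r$ points in $\PP^{r-1}$ need generators in every degree up to $\frac14\sqrt{r/\log r}$.

Our starting point is the work of Huang, Perlman, Polini, Raicu and Sammartano \cite{HPPRS} on the relations between $2\times 2$ minors. They use the transpose duality of Sam and Snowden \cite{SS} to pass between two problems that have the same representation theory but different geometry, and they apply the Kempf--Weyman technique on whichever side is more convenient. We do the same with the rings \eqref{eq:points}. If $\sum w_i=rn$, then $R_k$ is governed by the rectangular Young diagram with $r$ rows and $kn$ columns, and transposing it gives a second description of $R_k$:
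\[
\ytableausetup{smalltableaux,aligntableaux=center}
\renewcommand{\arraystretch}{2}
\begin{array}{c|c}
 \mbox{symmetric side} & \mbox{exterior side}\\ \hline
 \ydiagram{4,4} & \ydiagram{2,2,2,2}\\[1em] \hline
 \bigl(\bigotimes_i\Sym^{kw_i}\CC^r\bigr)^{\SL_r} & \bigl(\bigotimes_i\bw^{kw_i}\CC^{kn}\bigr)^{\SL_{kn}}\\ \hline
 R_a\oo R_b\to R_{a+b}\mbox{ is onto} & \mbox{restriction to }\CC^{an}\oplus\CC^{bn}\mbox{ is injective}
\end{array}
\]
The equality of the two spaces of invariants is classical: it follows from skew Howe duality \cite{Howe}, and is a case of the reciprocity in \cite{DW}. What we use is the last row. On the exterior side the degree $k$ becomes the dimension of a vector space, so a splitting of the degree can be moved around a Grassmannian. The argument has three steps.

\medskip

\noindent{\bf Step 1.} We give numerical conditions under which the Cartan product of two irreducible $\GL_N$-representations is surjective on a given pair of weight spaces. After transposing, this is a vanishing statement on a product of Grassmannians. Bott's theorem reduces it to linear inequalities with a margin that does not involve $N$. Theorem~\ref{thm:points} is the case of rectangular partitions.

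\medskip

\noindent{\bf Step 2.} For a general group we filter $\Sym(E\oo\CC^N)^G$ by highest weights for $\GL_N$, as in Popov's contraction \cite{Popov}, so that multiplication becomes the Cartan product. The algebra of highest weight vectors is finitely generated and independent of $N$. Dirichlet's approximation theorem lets us factor a monomial in its generators in a way that satisfies the inequalities of Step~1. It follows that every invariant whose multidegree is close to a large multiple of $w$ lies in the ideal generated by $R(w)_K$.

\medskip

\noindent{\bf Step 3.} We bound the syzygies by means of iterated kernels of multiplication maps, an algebraic version of the tensor powers of kernel bundles in \cite{EL}. These kernels are graded pieces of ideals that do not depend on $w$ and are stable under permuting the points. Such ideals are generated in bounded degree by the noetherianity theorem of Cohen and Hillar--Sullivant \cite{Cohen,HS}, and Step~2 applies to the coefficients of their generators.

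\medskip

Steps 1 and 2 are effective, so the bound on the generators is explicit for every $G$ (Proposition~\ref{prop:split}). Step~3 gives no explicit value for $\beta_p$ when $p\geq1$.

\medskip

\noindent{\bf Organization.} Section~\ref{sec:prelim} collects the representation theory that we need. Step~1 and Theorem~\ref{thm:points} occupy Section~\ref{sec:cartan}, and Step~2 is carried out in Section~\ref{sec:filtration}. Theorem~\ref{thm:main} and Corollary~\ref{cor:presentation} are proved in Section~\ref{sec:proof}. Section~\ref{sec:lower} contains the lower bound and a question.

\section{Preliminaries}\label{sec:prelim}

In this section we fix notation, and we derive by transposition the resolution used in Section~\ref{sec:cartan}. Our references are \cite{SS} for polynomial functors and \cite{Weyman} for Schur functors and Bott's theorem.

\subsection{Partitions and weights}\label{subsec:partitions}

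Let $\mc{P}_r$ be the set of partitions with at most $r$ parts. The size of $\la$ is $|\la|$, its conjugate is $\la'$, and $(a^s)$ has $s$ parts equal to $a$. Partitions are added part by part. For $\la\in\mc{P}_r$ and $1\leq s\leq r$, the number of columns of length $s$ is
\[
 m_s(\la)=\la_s-\la_{s+1}.
\]
A \defi{weight} is a vector $v\in\ZZ_{\geq0}^N$. For $J\subseteq[N]=\{1,\dots,N\}$ we put $v_J=\sum_{i\in J}v_i$ and $|v|=v_{[N]}$. For any integer vector we put $\|v\|=\sum_i|v_i|$.

Let $\mc{T}$ be the set of $t\in\ZZ^r$ with $0\leq t_s\leq s$ for all $s$. For $t\in\mc{T}$ and $J\subseteq[N]$ we define
\begin{equation}\label{eq:delta}
 \delta_{J,t}(\la,v)=v_J-\sum_{s=1}^r t_s\,m_s(\la),\qquad \gamma(t)=\sum_{s=1}^r t_s(s-t_s).
\end{equation}
The function $\delta_{J,t}$ is additive in $(\la,v)$, and $\gamma(t)\leq r^3$. The sum $\sum_s t_s\,m_s(\la)$ lies between $0$ and $|\la|$. If $J=[N]$ and $t=(1,2,\dots,r)$, then $\delta_{J,t}(\la,v)=|v|-|\la|$.

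\subsection{Transpose duality}\label{subsec:transpose}

We write $\Sc_\la$ for the Schur functor, with $\Sc_{(d)}=\Sym^d$ and $\Sc_{(1^d)}=\bw^d$. \defi{Transpose duality} is an exact involution of the category of polynomial functors that preserves tensor products and sends $\Sc_\la$ to $\Sc_{\la'}$ \cite{SS}. It takes the algebra $\Sym$ to the algebra $\bw$, and therefore $\Sym$-modules to $\bw$-modules. Applied in one variable, it exchanges the two Cauchy formulas
\begin{equation}\label{eq:cauchy}
 \Sym(F\oo V)=\bigoplus_\la\Sc_\la F\oo\Sc_\la V,\qquad \bw(F\oo V)=\bigoplus_\la\Sc_{\la'}F\oo\Sc_\la V.
\end{equation}

\begin{lemma}\label{lem:resolution}
Let $\mc{S}$ be a subbundle of a vector bundle $\mc{F}$ on a variety, and let $d,e\geq 0$. The quotient
\[
 \mc{E}=\bw^{d+e}\mc{F}\Big/\left(\bw^{e+1}\mc{S}\wedge\bw^{d-1}\mc{F}\right)
\]
is a vector bundle. It has a resolution $0\to\mc{C}_d\to\cdots\to\mc{C}_0\to\mc{E}\to0$, natural in $(\mc{S},\mc{F})$, with
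\[
 \mc{C}_0=\bw^{d+e}\mc{F},\qquad \mc{C}_j=\Sc_{(j,1^e)}\mc{S}\oo\bw^{d-j}\mc{F}\quad\mbox{ for }1\leq j\leq d.
\]
\end{lemma}

\begin{proof}
By \cite{BE}, the $\Sym$-module $\Sym/\Sym^{>e}$ has a functorial free resolution whose $j$-th term, for $j\geq1$, is $\Sc_{(e+1,1^{j-1})}\oo\Sym$. Transposing gives a resolution of the $\bw$-module $\bw/\bw^{>e}$ with $j$-th term $\Sc_{(j,1^e)}\oo\bw$. We evaluate it on $\mc{S}$ and tensor over $\bw\mc{S}$ with $\bw\mc{F}$. The inclusion $\mc{S}\subseteq\mc{F}$ splits locally, so $\bw\mc{F}$ is locally free over $\bw\mc{S}$ and exactness is preserved. The part of degree $d+e$ is the required complex. A local splitting also shows that $\mc{E}$ is locally free.
\end{proof}

\subsection{The Cartan product}\label{subsec:cartan}

Let $V=\CC^N$, and write $M_v$ for the $v$-weight space of a $\GL(V)$-representation $M$. For $\la,\mu\in\mc{P}_N$ the tensor product $\Sc_\la V\oo\Sc_\mu V$ contains exactly one copy of $\Sc_{\la+\mu}V$, generated by the product of the highest weight vectors. Every other constituent has highest weight strictly smaller than $\la+\mu$ in the dominance order. The projection
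\[
 \Sc_\la V\oo\Sc_\mu V\lra\Sc_{\la+\mu}V
\]
is the \defi{Cartan product}. It is defined up to a non-zero scalar, and the scalars can be chosen so that $\bigoplus_\la\Sc_\la V$ is a commutative algebra, the total coordinate ring of the flag variety.

\subsection{Bott's theorem}\label{subsec:bott}

We need the following case of \cite[Corollary~4.1.9]{Weyman}.

\begin{lemma}\label{lem:bott}
Let $\dim F=a+b$, let $\mc{S}$ be the tautological subbundle of rank $b$ on $\Gr(b,F)$, and let $\alpha\in\mc{P}_b$. If $\Sc_\alpha\mc{S}$ has non-zero cohomology, then there is an integer $0\leq t\leq b$ such that $\alpha_i\geq a+t$ for $i\leq t$ and $\alpha_i\leq t$ for $i>t$. The only non-zero group is then
\[
 H^{ta}(\Gr(b,F),\Sc_\alpha\mc{S})=\Sc_\nu F,\qquad \nu=(\alpha_1-a,\dots,\alpha_t-a,\,t^a,\,\alpha_{t+1},\dots,\alpha_b).
\]
\end{lemma}

The statement remains valid when the Grassmannian is a point. For $b=0$ we take $t=0$, and for $a=0$ we take $t$ to be the side of the largest square contained in $\alpha$.

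\section{The Cartan product on weight spaces}\label{sec:cartan}

This section is devoted to the following criterion, on which the rest of the paper depends. We use the notation \eqref{eq:delta}. Since weights can be padded with zeros, we assume that $N\geq r$.

\begin{theorem}\label{thm:cartan}
Let $\la,\mu\in\mc{P}_r$, and let $v,v'$ be weights with $|v|=|\la|$ and $|v'|=|\mu|$. Suppose that
\begin{equation}\label{eq:hypothesis}
 \delta_{J,t}(\la,v)>0\quad\Longrightarrow\quad\delta_{J,t}(\mu,v')\geq\gamma(t)
\end{equation}
for every $J\subseteq[N]$ and every $t\in\mc{T}$ with $t_s\leq m_s(\mu)$ for all $s$. Then the Cartan product
\[
 (\Sc_\la V)_v\oo(\Sc_\mu V)_{v'}\lra(\Sc_{\la+\mu}V)_{v+v'}
\]
is surjective.
\end{theorem}

Before the proof, we apply the criterion to the \defi{weight rings} of \cite{HM}, which are the coordinate rings of torus quotients of flag varieties.

\begin{corollary}\label{cor:weight-rings}
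Let $\la\in\mc{P}_r$ and $|w|=|\la|$. The ring $R=\bigoplus_k(\Sc_{k\la}V)_{kw}$ satisfies $R_1\cdot R_k=R_{k+1}$ for
\[
 k\geq\sum_{s\,:\,\la_s>\la_{s+1}}\lfloor s^2/4\rfloor.
\]
\end{corollary}

\begin{proof}
Take $v=w$ and $(\mu,v')=(k\la,kw)$. The vectors $t$ to be considered have $t_s=0$ when $\la_s=\la_{s+1}$, so $\gamma(t)\leq k$. If $\delta_{J,t}(\la,w)>0$, then $\delta_{J,t}(k\la,kw)=k\,\delta_{J,t}(\la,w)\geq k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
By \eqref{eq:cauchy} we have $\Sym(\CC^r\oo V)^{\SL_r}=\bigoplus_j\Sc_{(j^r)}V$. This ring is a domain, so its multiplication is the Cartan product. Thus \eqref{eq:points} is the weight ring of $\la=(n^r)$, where $|w|=rn$, and the first assertion is Corollary~\ref{cor:weight-rings}. For $k\geq\lfloor r^2/4\rfloor$ and $j\geq1$ it gives $R_{jk}=R_1^{(j-1)k}\cdot R_k\subseteq R_k^j$.
\end{proof}

\begin{example}\label{ex:six}
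For six points in the plane we have $\la=(2,2,2)$ and $w=(1^6)$. If $|J|=5$ and $t=(0,0,2)$, then $\delta_{J,t}(\la,w)=1$ and $\gamma(t)=2$, so \eqref{eq:hypothesis} fails for the product $R_1\oo R_1\to R_2$. This product is indeed not surjective: the moduli space is a double cover of $\PP^4$, with $\dim R_1=5$ and $\dim R_2=16$ \cite{DO}.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:cartan}]
Put $a_s=m_s(\la)$, $b_s=m_s(\mu)$, $k_s=a_s+b_s$ and $u=v+v'$.

\medskip

\noindent\emph{Reduction to rectangles.} For $\nu\in\mc{P}_r$ let $B_\nu=\bigotimes_{s=1}^r\Sc_{(m_s(\nu)^s)}V$. Cartan products give surjections $B_\nu\to\Sc_\nu V$, and also a map $B_\la\oo B_\mu\to B_{\la+\mu}$ that is compatible with them. It is therefore enough to show that $(B_\la)_v\oo(B_\mu)_{v'}\to(B_{\la+\mu})_u$ is surjective.

Choose Hermitian inner products invariant under the unitary group of $V$. Distinct weight spaces are orthogonal, and the adjoint of a Cartan product is the equivariant inclusion in the opposite direction, which is unique up to a scalar. Let $\iota:B_{\la+\mu}\to B_\la\oo B_\mu$ be the tensor product of the inclusions
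\begin{equation}\label{eq:inclusions}
 \Sc_{(k_s^s)}V\lra\Sc_{(a_s^s)}V\oo\Sc_{(b_s^s)}V.
\end{equation}
We have to prove that if $f\in(B_{\la+\mu})_u$ and the component of $\iota(f)$ in $(B_\la)_v\oo(B_\mu)_{v'}$ vanishes, then $f=0$.

\medskip

\noindent\emph{Passage to the exterior side.} Choose vector spaces $F_s=F'_s\oplus F''_s$ with $\dim F_s'=a_s$ and $\dim F_s''=b_s$, and let $F=F'\oplus F''$ be their direct sum. Let $H=\prod_s\GL(F_s)$, and let $\chi$ be the character $\prod_s(\det F_s)^s$. We indicate $\chi$-isotypic components by a superscript. Since $(\det F_s)^s=\Sc_{(s^{k_s})}F_s$, the second formula in \eqref{eq:cauchy} gives
\[
 B_{\la+\mu}=\bw(F\oo V)^\chi,\qquad (B_{\la+\mu})_u=\Bigl(\bigotimes_{i=1}^N\bw^{u_i}F\Bigr)^\chi.
\]
In the same way $B_\la\subseteq\bw(F'\oo V)$ and $B_\mu\subseteq\bw(F''\oo V)$. Under the identification
\[
 \bw(F_s\oo V)=\bw(F_s'\oo V)\oo\bw(F_s''\oo V),
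\]
a vector that transforms by $\det^s$ under $\GL(F_s)$ does so under both $\GL(F'_s)$ and $\GL(F''_s)$. This gives a $\GL(V)$-equivariant injection as in \eqref{eq:inclusions}, so it agrees with \eqref{eq:inclusions} up to a scalar. Our assumption on $f$ therefore says that its component in
\begin{equation}\label{eq:component}
 \bigotimes_{i=1}^N\left(\bw^{v_i}F'\oo\bw^{v_i'}F''\right)
\end{equation}
is zero.

\medskip

\noindent\emph{Moving the splitting.} Let $Y=\prod_s\Gr(b_s,F_s)$, a homogeneous space for $H$. Let $\mc{S}=\bigoplus_s\mc{S}_s$ be the sum of the tautological subbundles, and let $\mc{F}=F\oo\mc{O}_Y$. Let $\mc{E}_i$ be the quotient of $\bw^{u_i}\mc{F}$ given by Lemma~\ref{lem:resolution} with $(d,e)=(v_i,v_i')$, and define $\mc{K}$ by the exact sequence
\[
 0\lra\mc{K}\lra\bigotimes_{i=1}^N\bw^{u_i}\mc{F}\lra\bigotimes_{i=1}^N\mc{E}_i\lra0.
\]
At the point of $Y$ where $\mc{S}=F''$, the fiber of $\mc{E}_i$ is $\bigoplus_{j\geq v_i}\bw^jF'\oo\bw^{u_i-j}F''$. As $f$ transforms by $\chi$, it is homogeneous in $F'$ of degree $\sum_s sa_s=|\la|=|v|$. The only summand of this degree in the fiber of $\bigotimes_i\mc{E}_i$ is \eqref{eq:component}. Hence the section of $\bigotimes_i\mc{E}_i$ defined by $f$ vanishes at this point, and by equivariance it vanishes everywhere. So $f\in H^0(Y,\mc{K})^\chi$, and it remains to show that this space is zero.

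\medskip

\noindent\emph{The vanishing.} The tensor product of the resolutions of the bundles $\mc{E}_i$ gives a finite $H$-equivariant exact sequence $\cdots\to\mc{D}_2\to\mc{D}_1\to\mc{K}\to0$. Here $\mc{D}_j$ is the direct sum of the bundles
\begin{equation}\label{eq:term}
 \bigotimes_{i\in J}\Sc_{(j_i,1^{v_i'})}\mc{S}\ \oo\ \bigotimes_{i\in J}\bw^{v_i-j_i}F\ \oo\ \bigotimes_{i\notin J}\bw^{u_i}F,
\end{equation}
over all $J\subseteq[N]$ and all integers $1\leq j_i\leq v_i$, $i\in J$, with sum $j$. In particular $j\leq v_J$. It suffices to prove that $H^{j-1}(Y,\mc{D}_j)^\chi=0$ for every $j\geq1$.

Suppose that the summand \eqref{eq:term} contributes to this group. Its first factor is a direct sum of bundles $\bigotimes_s\Sc_{\alpha^s}\mc{S}_s$ with
\begin{equation}\label{eq:size}
 \sum_s|\alpha^s|=j+v'_J,
\end{equation}
and its other factors form a polynomial representation of $H$. We apply the K\"unneth formula and Lemma~\ref{lem:bott} to a choice of $(\alpha^s)$ that contributes. This gives integers $t_s\leq b_s$ and partitions $\nu^s$ such that
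\begin{equation}\label{eq:degree}
 j-1=\sum_st_sa_s,
\end{equation}
and such that $\chi$ occurs in the tensor product of $\bigotimes_s\Sc_{\nu^s}F_s$ with a polynomial representation. By Pieri's rule $\nu^s$ is contained in $(s^{k_s})$. The first $t_s$ parts of $\nu^s$ then lie between $t_s$ and $s$, so $t\in\mc{T}$. The other $k_s-t_s$ parts are at most $t_s$, so
\begin{equation}\label{eq:bound}
 |\alpha^s|=|\nu^s|\leq t_ss+t_s(k_s-t_s)=t_sk_s+t_s(s-t_s).
\end{equation}
From $j\leq v_J$ and \eqref{eq:degree} we get $\delta_{J,t}(\la,v)\geq1$. From \eqref{eq:size}, \eqref{eq:degree} and \eqref{eq:bound} we get
\[
 1+\sum_st_sa_s+v'_J\leq\sum_st_s(a_s+b_s)+\gamma(t),
\]
that is, $\delta_{J,t}(\mu,v')\leq\gamma(t)-1$. This contradicts \eqref{eq:hypothesis}.
\end{proof}

\section{A filtration on the ring of invariants}\label{sec:filtration}

We return to a general pair $(G,A)$. To treat all $N$ together, let $A^{\oo\infty}$ be the union of the algebras $A^{\oo N}$, and let
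\[
 P=(A^{\oo\infty})^G=\bigoplus_uP_u,\qquad P_u=\Bigl(\bigotimes_iA_{u_i}\Bigr)^G.
\]
Weights are now finitely supported sequences of non-negative integers, and $R(w)_k=P_{kw}$. We prove a divisibility statement that allows a bounded error in the multidegree. This extra freedom is what will let us handle syzygies.

\begin{theorem}\label{thm:divisible}
There is an integer $K\geq1$, and for each integer $c\geq0$ an integer $k(c)$, such that
\[
 P_u=P_{Kw}\cdot P_{u-Kw}
\]
for all weights $u,w$ and all $k\geq k(c)$ with $\|u-kw\|\leq c$.
\end{theorem}

Taking $G$-invariants is exact, so throughout this section we may assume that $A=\Sym(E)$. Given $u$ and $w$, choose $N\geq r$ so that both are supported on $[N]$, and let $V=\CC^N$. Then $P_u$ is the $u$-weight space of
\[
 \Sym(E\oo V)^G=\bigoplus_{\la\in\mc{P}_r}(\Sc_\la E)^G\oo\Sc_\la V.
\]
Think of $\Sym(E\oo V)$ as the polynomial ring on an $r\times N$ matrix. Its highest weight vectors for $\GL(V)$ span the subalgebra generated by the $s\times s$ minors of the first $s$ columns, for $1\leq s\leq r$. This subalgebra does not depend on $N$. Neither does its ring of $G$-invariants $D$, which is finitely generated by Hilbert's theorem.

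Fix non-zero generators $f_1,\dots,f_\ell$ of $D$ that are highest weight vectors, of weights $\la^1,\dots,\la^\ell\in\mc{P}_r$. For $x\in\ZZ_{\geq0}^\ell$ the monomial $f^x=\prod_gf_g^{x_g}$ generates an irreducible $\GL(V)$-representation
\[
 M(x)\simeq\Sc_{\la(x)}V,\qquad\la(x)=\sum_{g=1}^\ell x_g\la^g.
\]
The monomials span $D$, so the $M(x)$ span $\Sym(E\oo V)^G$. We define constants
\begin{equation}\label{eq:constants}
 Q=4\Bigl(1+\sum_{g=1}^\ell|\la^g|\Bigr),\qquad q=Q^\ell,\qquad\kappa(c)=4qc+2q(r^3+1).
\end{equation}

\begin{lemma}\label{lem:rounding}
Suppose that $k\geq\kappa(c)$, $\|u-kw\|\leq c$ and $|\la(x)|=|u|$. There exist an integer $1\leq a\leq q$ and a vector $y\in\ZZ^\ell$ with $0\leq y_g\leq x_g$ for all $g$, such that
\[
 (\la,v)=(\la(y),aw)\quad\mbox{ and }\quad(\mu,v')=(\la(x-y),u-aw)
\]
satisfy the hypotheses of Theorem~\ref{thm:cartan}.
\end{lemma}

\begin{proof}
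By Dirichlet's theorem on simultaneous approximation, there are integers $1\leq a\leq Q^\ell$ and $y_1,\dots,y_\ell$ with
\[
 \left|y_g-\frac{a}{k}\,x_g\right|\leq\frac1Q\quad\mbox{ for all }g.
\]
Since $a\leq k$ and $Q>1$, we have $0\leq y_g\leq x_g$. Since $k\geq q+c$, the entries of $u-aw$ are non-negative.

Fix $J\subseteq[N]$ and $t\in\mc{T}$, and write $\delta=\delta_{J,t}(\la(x),u)$ and $\delta_1=\delta_{J,t}(\la(y),aw)$. The remarks following \eqref{eq:delta} give
\begin{equation}\label{eq:close}
 \left|\delta_1-\frac ak\,\delta\right|\leq\frac ak\,\|u-kw\|+\frac1Q\sum_g|\la^g|\leq\frac14+\frac14=\frac12.
\end{equation}
For $J=[N]$ and $t=(1,2,\dots,r)$ we have $\delta=0$, so the integer $\delta_1$ vanishes as well. This shows that $|v|=|\la|$, and hence that $|v'|=|\mu|$.

For general $J$ and $t$, suppose that $\delta_1\geq1$. Then \eqref{eq:close} gives $a\delta/k\geq\delta_1/2$, so
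\[
 \delta_{J,t}(\mu,v')=\delta-\delta_1\geq\left(\frac{k}{2q}-1\right)\delta_1\geq r^3\geq\gamma(t).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:split}
If $k\geq\kappa(c)$ and $\|u-kw\|\leq c$, then
\begin{equation}\label{eq:split}
 P_u=\sum_{a=1}^qP_{aw}\cdot P_{u-aw}.
\end{equation}
In particular, every $R(w)$ is generated in degrees less than $2q(r^3+1)$.
\end{proposition}

\begin{proof}
We show that the right side of \eqref{eq:split} contains $M(x)_u$ whenever $|\la(x)|=|u|$, by induction on $\la(x)$ in the dominance order. Take $a$ and $y$ from Lemma~\ref{lem:rounding}, and consider the multiplication map
\[
 M(y)\oo M(x-y)\lra\Sym(E\oo V)^G.
\]
It sends $f^y\oo f^{x-y}$ to $f^x$, so it maps the Cartan component isomorphically onto $M(x)$. It maps the other constituents into the sum $M'$ of the $M(x')$ with $\la(x')$ strictly dominated by $\la(x)$.

Let $h\in M(x)_u$. By Theorem~\ref{thm:cartan}, there is a tensor in $M(y)_{aw}\oo M(x-y)_{u-aw}$ whose Cartan component maps to $h$. The image of this tensor lies in $P_{aw}\cdot P_{u-aw}$, and it differs from $h$ by an element of $M'_u$. The induction hypothesis applies to that element, which proves \eqref{eq:split}. The last assertion is the case $c=0$.
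\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:divisible}]
Let $K=q!$ and $k(c)=\kappa(c)+q^2K$. Since $\|(u-aw)-(k-a)w\|=\|u-kw\|$, we can apply \eqref{eq:split} a total of $qK$ times. Thus $P_u$ is spanned by products $h_1\cdots h_{qK}\cdot h$, with $h\in P$ and $h_i\in P_{a_iw}$ for some $1\leq a_i\leq q$. In each product some value $a$ occurs at least $K$ times among the $a_i$. The product of $K/a$ of the corresponding factors lies in $P_{Kw}$, and the product of all the remaining factors lies in $P_{u-Kw}$.
\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

We keep the ring $P$ and the constants $K$ and $k(c)$ of Section~\ref{sec:filtration}, for an arbitrary $A$. In Section~\ref{subsec:kernels} we extend Theorem~\ref{thm:divisible} to iterated kernels of multiplication. We deduce Theorem~\ref{thm:main} in Section~\ref{subsec:tor}, and Corollary~\ref{cor:presentation} in Section~\ref{subsec:presentation}.

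\subsection{Iterated kernels}\label{subsec:kernels}

For $p\geq0$ the algebra $P^{\oo p}\oo P$ is graded by tuples of weights $(v^1,\dots,v^p;u)$. For $1\leq j\leq p$ we define a ring homomorphism
\[
 \phi_j:P^{\oo p}\oo P\lra P^{\oo(p-1)}\oo P\oo\CC[z_1,z_2,\dots].
\]
It sends a tensor $h_1\oo\cdots\oo h_p\oo h$ of degree $(v^1,\dots,v^p;u)$ to
\[
 h_1\oo\cdots\oo\widehat{h_j}\oo\cdots\oo h_p\oo h_jh\oo z^{v^j}.
\]
Let $I_p=\bigcap_j\ker(\phi_j)$, with $I_0=P$. Because of the factor $z^{v^j}$, distinct multidegrees have distinct images, so $I_p$ is a multigraded ideal. In each multidegree it is the common kernel of the $p$ maps that multiply one of the first $p$ factors into the last one.

\begin{lemma}\label{lem:noetherian}
There is an integer $c_p$ such that $I_p$ is generated by multihomogeneous elements of total degree at most $c_p$.
\end{lemma}

\begin{proof}
We use the following theorem \cite{Cohen}, \cite[Theorem~1.1]{HS}: for fixed $m$, the ideals of $\CC[x_{a,i}:1\leq a\leq m,\ i\geq1]$ that are stable under permutations of the index $i$ satisfy the ascending chain condition. The ring $(A^{\oo\infty})^{\oo(p+1)}$ is an equivariant quotient of this polynomial ring for $m=r(p+1)$, and $I_p$ is stable under permutations. So the extension of $I_p$ to $(A^{\oo\infty})^{\oo(p+1)}$ is generated by the orbits of finitely many multihomogeneous elements of $I_p$. Applying the Reynolds operator of $G^{p+1}$, we see that the same orbits generate $I_p$. Permutations preserve the total degree, and the lemma follows.
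\end{proof}

Now fix $w$, and put $R=R(w)$, $W=R_K$ and $S=\Sym(W)$. Let $Z_p\subseteq W^{\oo p}\oo R$ be the graded $R$-submodule whose part of degree $k$ is
\[
 (Z_p)_k=(I_p)_{(Kw,\dots,Kw;\,kw)}\subseteq W^{\oo p}\oo R_k.
\]
We have $Z_0=R$. The description of $I_p$ as a common kernel gives exact sequences of graded $S$-modules
\begin{equation}\label{eq:kernels}
 0\lra Z_{p+1}(-K)\lra W\oo Z_p(-K)\lra WZ_p\lra0.
\end{equation}
Set $k_p=k(c_p)$, which does not depend on $w$.

\begin{lemma}\label{lem:Zp}
The module $Z_p/WZ_p$ vanishes in degrees $k\geq k_p$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:noetherian}, $(Z_p)_k$ is spanned by multihomogeneous products $g\cdot(h_1\oo\cdots\oo h_p\oo h)$, where $g\in I_p$ and $h\in P_u$ with $\|u-kw\|\leq c_p$. By Theorem~\ref{thm:divisible}, $h$ is a sum of products $h'h''$ with $h'\in W$ and $h''\in P_{u-Kw}$. For each of them $g\cdot(h_1\oo\cdots\oo h_p\oo h'')$ belongs to $(Z_p)_{k-K}$.
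\end{proof}

\subsection{The vanishing of Tor}\label{subsec:tor}

We prove by induction on $i$ that, for all $p\geq0$,
\begin{equation}\label{eq:tor}
 \Tor_i^S(Z_p,\CC)_j=0\quad\mbox{ for }j\geq iK+\max(k_p,\dots,k_{p+i}).
\end{equation}
The case $i=0$ is Lemma~\ref{lem:Zp}. For $i\geq1$ and $j$ in the stated range, consider the maps
\[
 \Tor_i^S(W\oo Z_p(-K),\CC)_j\lra\Tor_i^S(WZ_p,\CC)_j\lra\Tor_i^S(Z_p,\CC)_j.
\]
The first is surjective by \eqref{eq:kernels}, since $\Tor_{i-1}^S(Z_{p+1},\CC)_{j-K}=0$ by induction. The second is surjective because $\Tor_i^S(Z_p/WZ_p,\CC)_j$ is a subquotient of $\bw^iW\oo(Z_p/WZ_p)_{j-iK}$, which is zero by Lemma~\ref{lem:Zp}. Their composite is a sum of multiplications by elements of $W$, and these annihilate $\Tor_i^S(Z_p,\CC)$. A surjective zero map has zero target, so \eqref{eq:tor} holds.

Taking $p=0$ gives the first assertion of Theorem~\ref{thm:main}, with $\beta_i=iK+\max(k_0,\dots,k_i)$. For the second, let $g_0=1,g_1,\dots,g_m$ be minimal homogeneous generators of $R$ as an $S$-module. Consider the polynomial ring over $S$ on symbols $g_1,\dots,g_m$. Impose the minimal $S$-linear relations among $g_0,\dots,g_m$, which have degree at most $\beta_1$. Impose also an expression for each product $g_ig_j$ as an $S$-linear combination of $g_0,\dots,g_m$; these have degree at most $2\beta_0$. The quotient is spanned over $S$ by $g_0,\dots,g_m$, which satisfy the defining relations of the module $R$. It therefore maps isomorphically onto $R$, and Theorem~\ref{thm:main} is proved.\qed

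\subsection{Finite presentation}\label{subsec:presentation}

By a \defi{system} we mean a family of vector spaces $T_k(I)$, indexed by integers $k\geq1$ and non-empty finite sets $I$, and functorial in bijections of $I$, together with natural bilinear products
\[
 T_a(I)\oo T_b(I)\lra T_{a+b}(I),\qquad \boxtimes:T_k(I)\oo T_k(I')\lra T_k(I\sqcup I').
\]
Both products are required to be associative and commutative, and to satisfy
\begin{equation}\label{eq:interchange}
 (f\boxtimes g)(f'\boxtimes g')=ff'\boxtimes gg'.
\end{equation}
Systems are defined by identities, so they can be described by generators and relations. Corollary~\ref{cor:presentation} asserts that finitely many of each suffice for the system $\mc{R}_k(I)=(A_k^{\oo I})^G$.

For fixed $k$, the product $\boxtimes$ makes $T_k$ a \defi{twisted commutative algebra} (tca) without unit. By Schur--Weyl duality, tca's are equivalent to commutative algebras in the category of polynomial functors \cite{SS}. The next lemma is standard.

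\begin{lemma}\label{lem:tca}
If $U$ is a finite dimensional representation of a reductive group $H$, then the tca $I\mapsto(U^{\oo I})^H$ is finitely presented.
\end{lemma}

\begin{proof}
After adjoining a unit, the corresponding algebra is $\mf{B}(V)=\Sym(U\oo V)^H$. Its partitions have at most $d=\dim U$ parts. A polynomial functor whose partitions have at most $d'$ parts has finite length if its value on $\CC^{d'}$ is finite dimensional. Since $\mf{B}(\CC^d)$ is finitely generated, $\mf{B}$ is generated by a subfunctor $\mf{G}$ of finite length. The minimal relations are given by $\Tor_1^{\Sym(\mf{G})}(\mf{B},\CC)$. This is a subquotient of $\mf{G}\oo\mf{B}$, so its partitions have at most $2d$ parts. Its value on $\CC^{2d}$ is finite dimensional by the Hilbert basis theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:presentation}]
Let $\beta$ be as in Theorem~\ref{thm:main}. Lemma~\ref{lem:tca} applies to each $\mc{R}_k$. It also applies to the tca $I\mapsto\mc{R}_a(I)\oo\mc{R}_b(I)$, with $H=G\times G$ and $U=A_a\oo A_b$.

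We define a finitely presented system $T$, with a map $\pi:T\to\mc{R}$, as follows. First take the generators and relations from finite presentations of the tca's $\mc{R}_1,\dots,\mc{R}_\beta$. They give tca maps $\sigma:\mc{R}_k\to T_k$ for $k\leq\beta$, with $\pi\sigma$ equal to the identity. Next, for $a+b\leq\beta$, consider the two maps
\[
 \mc{R}_a(I)\oo\mc{R}_b(I)\lra T_{a+b}(I),\qquad f\oo f'\mapsto\sigma(ff')\quad\mbox{ and }\quad f\oo f'\mapsto\sigma(f)\sigma(f').
\]
We add the relations saying that they agree on a finite set of generators of the source. By \eqref{eq:interchange} both are tca maps, so they agree everywhere.

Each ring $\bigoplus_k\mc{R}_k(I)$ is presented in degrees at most $\beta$. Hence $\sigma$ extends uniquely to a ring homomorphism in all degrees, naturally in $I$. We check by induction on $k$ that $\sigma$ respects $\boxtimes$ in degree $k$. This is known for $k\leq\beta$. For $k>\beta$ we have $\mc{R}_k(I)=\mc{R}_K(I)\cdot\mc{R}_{k-K}(I)$ for every $I$, since $k>\beta_0$. So it is enough to consider elements $ff'\boxtimes gg'$ with $f,g$ of degree $K$, and for these the claim follows from \eqref{eq:interchange} and the induction hypothesis.

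Thus $\sigma:\mc{R}\to T$ is a map of systems. It is injective because $\pi\sigma$ is the identity, and surjective because its image contains the generators of $T$.
\end{proof}

\section{Generators of large degree}\label{sec:lower}

Let $b(r)$ be the largest degree of a minimal generator of a ring \eqref{eq:points}, as $N$ and $w$ vary. Theorem~\ref{thm:points} and Example~\ref{ex:six} give $b(2)=1$, $b(3)=2$ and $b(r)\leq\lfloor r^2/4\rfloor$. We do not know the true order of growth.

\begin{question}
Is $b(r)$ bounded by a linear function of $r$? Are the relations of the rings \eqref{eq:points} generated in degrees bounded by a polynomial in $r$?
\end{question}

The exterior side also gives a lower bound for $b(r)$. If we fix the degree and let $r$ grow, then on that side the group stays the same and only the number of tensor factors increases, so dimensions are easy to estimate.

\begin{proposition}\label{prop:lower}
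The ring of invariants of $2r$ points of weight one in $\PP^{r-1}$ has a minimal generator in every degree $k$ with $1\leq k\leq\frac14\sqrt{r/\log r}$.
\end{proposition}

\begin{proof}
Let $F=\CC^{2k}$ and $d_k=\binom{2k}{k}$. By \eqref{eq:cauchy},
\[
 R_k\simeq\left(\bigl(\bw^kF\bigr)^{\oo2r}\right)^{\SL(F)},
\]
so $\dim R_k\leq d_k^{2r}$ for all $k$. Let $n_\nu$ be the multiplicity of $\Sc_\nu F$ in $(\bw^kF)^{\oo r}$. Since $\bw^kF$ is self-dual for $\SL(F)$, we have $\dim R_k=\sum_\nu n_\nu^2$. The Cauchy--Schwarz inequality and \eqref{eq:cauchy} give
\[
 d_k^{2r}=\Bigl(\sum_{|\nu|=kr}n_\nu\dim\Sc_\nu F\Bigr)^2\leq\dim R_k\cdot\dim\Sym^{kr}(F\oo F)\leq\dim R_k\cdot(kr+1)^{4k^2}.
\]
Suppose that $a+b=k$ with $a,b\geq1$. The three central terms of Vandermonde's identity show that
\[
 d_k\geq d_ad_b\left(1+\frac{2ab}{(a+1)(b+1)}\right)\geq\frac32\,d_ad_b.
\]
The decomposable elements of $R_k$ therefore span a space of dimension at most $(k-1)(4/9)^rd_k^{2r}$. If $R_k$ contains no minimal generator, then
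\[
 (9/4)^r\leq(k-1)(kr+1)^{4k^2}.
\]
In the stated range $k<r$, so the right side is at most $r^{9k^2}\leq e^{9r/16}$. This is impossible, since $e^{9/16}<9/4$.
\end{proof}

\end{document}
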